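\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\rr}{\mathsf{r}}

\begin{document}

\title{\bf\Large Optimal Liouville theorem and universal blow-up estimates for $p$-Laplacian heat equations with a source on Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We first prove that the doubly nonlinear equation $\partial_tu^\sigma=\Delta_pu+u^s$ has no nontrivial non-negative entire solution on a complete Riemannian manifold with non-negative Ricci curvature, whenever $p>1$, $\sigma>0$ and $\max\{p-1,\sigma\}<s<p^*-1$. The upper bound on $s$ is optimal, and for $p\neq2$ the result is new already on $\R^n$. It follows from a universal pointwise estimate, which also shows that blow-up is of type I. Then we extend this estimate to the Dirichlet problem in bounded smooth domains of $\R^n$ for $p<n$. The proofs combine a weighted $p$-Bochner identity, related to the second variation of entropy on the $L^q$-Wasserstein space, $\frac1p+\frac1q=1$, with an energy inequality in which $\partial_tu$ is replaced by a relaxation running at the local time scale of the solution.
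\end{abstract}

\section{Introduction}

Liouville theorems link the geometry of a space with the singularities of nonlinear equations on it \cite{GS,SZ,GK,PQS,Q}. For superlinear parabolic equations, the absence of entire solutions is the source of blow-up rates, decay rates and a priori bounds which do not depend on the initial data.

Let $(M,g)$ be a complete connected Riemannian manifold of dimension $n\ge2$ with volume measure $\mu$. Let $p>1$, $q=\frac p{p-1}$ and $\sigma>0$. Put $p^*=\frac{np}{n-p}$ if $p<n$, and $p^*=\infty$ otherwise. We study
\begin{equation}\label{eq}
\partial_tu^\sigma=\Delta_pu+u^s,\qquad \Delta_pu=\nabla\cdot(|\nabla u|^{p-2}\nabla u),
\end{equation}
in the superlinear and Sobolev subcritical range
\begin{equation}\label{range}
\max\{p-1,\sigma\}<s<p^*-1.
\end{equation}
A \emph{solution} on an open subset of $M\times\R$ is a continuous function $u\ge0$ with $\nabla u\in L^p_{\rm loc}$ which satisfies \eqref{eq} in the sense of distributions. It is \emph{entire} if it is defined on $M\times\R$. Set
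\begin{equation}\label{abN}
a=\frac{s+1-p}{p},\qquad b=s-\sigma,\qquad N=\frac{s+1}{a}.
\end{equation}
Then \eqref{range} says exactly that $a>0$, $b>0$ and $N>n$.

The stationary problem is well understood. In 1981, Gidas and Spruck \cite{GS} proved that $-\Delta u=u^s$ has no positive solution if $\Ric\ge0$ and $1<s<2^*-1$. Serrin and Zou \cite{SZ} obtained the corresponding theorem for $\Delta_p$ on $\R^n$, and He, Sun and Wang \cite{HSW1} extended it to manifolds with $\Ric\geq0$.

For $\partial_tu=\Delta u+u^s$, Bidaut-V\'eron \cite{BV} adapted the method of Gidas and Spruck and reached $s<n(n+2)/(n-1)^2$. Pol\'a\v cik, Quittner and Souplet \cite{PQS} showed that parabolic Liouville theorems imply universal estimates. The full range was finally obtained by Quittner, with the help of the Giga--Kohn monotonicity formula \cite{GK}.

\begin{theorem}[Quittner \cite{Q}]\label{Quittner}
Let $M=\R^n$, $p=2$, $\sigma=1$ and $1<s<2^*-1$. Then \eqref{eq} has no positive classical entire solution. Moreover, every non-negative classical solution on $\Omega\times(T_1,T_2)$ satisfies
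$$
u(x,t)\le C(n,s)\left(d(x,\partial\Omega)^{-\frac2{s-1}}+(t-T_1)^{-\frac1{s-1}}+(T_2-t)^{-\frac1{s-1}}\right).
$$
\end{theorem}

This leaves the question of whether the theorem of Serrin and Zou also has a parabolic counterpart. The Giga--Kohn formula is tied to linear diffusion. For the porous medium equation with a source, Ammar and Souplet \cite{AS} covered the subcritical range for radial solutions, and a smaller range in general. Tedeev \cite{T} extended some of their estimates to \eqref{eq} on $\R^n$ with $\sigma\le p-1$, under an additional upper bound on $s$. To our knowledge, the Liouville theorem in the whole range \eqref{range} has remained open for $p\ne2$, even for $\partial_tu=\Delta_pu+u^s$ on $\R^n$.

Our first main theorem settles this question. Our concern is $p\neq2$, although the proof does not need to exclude $p=2$.

\begin{theorem}\label{main}
Assume \eqref{range}. Let $(M,g)$ be complete with $\Ric\ge-\kappa^2$, where $\kappa\ge0$. Let $\Omega\subset M$ be open and $-\infty\le T_1<T_2\le\infty$. Then every solution of \eqref{eq} on $\Omega\times(T_1,T_2)$ satisfies
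\begin{equation}\label{universal}
u(x,t)\le C\left(\kappa^{\frac1a}+d(x,M\setminus\Omega)^{-\frac1a}+(t-T_1)^{-\frac1b}+(T_2-t)^{-\frac1b}\right),
\end{equation}
where $C=C(n,p,\sigma,s)$ and negative powers of $\infty$ are zero.

In particular, if $\Ric\ge0$, then the only entire solution of \eqref{eq} is $u\equiv0$.
\end{theorem}

No growth, symmetry or strict positivity of $u$ is assumed, and there is no condition on the sectional curvature or on the volume of balls. Our second main result, Theorem \ref{Dirichlet}, is an estimate up to the boundary for the Dirichlet problem. It is stated in Section 2.

One step of the proof resembles the computation behind the $W$-entropy formula of Lei, Li and Wang \cite{LLW}. Along the geodesic flow on the $L^q$-Wasserstein space,
\begin{equation}\label{geodesic}
\partial_t\rho+\nabla\cdot(\rho|\nabla\phi|^{p-2}\nabla\phi)=0,\qquad\partial_t\phi+\frac1p|\nabla\phi|^p=0,
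\end{equation}
they derive from the $p$-Bochner formula of Kotschwar and Ni \cite{KN} that
\begin{equation}\label{LLW}
\frac{d^2}{dt^2}\int_M\rho\log\rho\,d\mu=\int_M|\nabla\phi|^{2p-4}\left(|\nabla^2\phi|_A^2+\Ric(\nabla\phi,\nabla\phi)\right)\rho\,d\mu .
\end{equation}
Here $A=g+(p-2)|\nabla\phi|^{-2}\nabla\phi\otimes\nabla\phi$ and $|T|_A^2=A^{ik}A^{jl}T_{ij}T_{kl}$. They then complete a square, using that the $A$-trace of $|\nabla\phi|^{p-2}\nabla^2\phi$ is $\Delta_p\phi$. Our elliptic estimate can be read as a local analogue of this computation for the R\'enyi entropy of dimension $N$, essentially at $\rho=u^{s+1}$ and $\phi=\rho^{-1/N}$. Since $N>n$, the positive term $(\frac1n-\frac1N)(\Delta_p\phi)^2$ is left over. It shows that a solution cannot be almost stationary near an almost maximal point. Every peak of $u$ therefore dissipates a definite amount of energy.

It remains to bound the total dissipation, and here $p\neq2$ causes a real difficulty. The formal local energy identity has the dissipation $u^{\sigma-1}|\partial_tu|^2$ and the flux $|\nabla u|^{p-1}|\partial_tu|$. Young's inequality leaves $u^{1-\sigma}|\nabla u|^{2p-2}$, which the energy does not control in general. Moreover, $\partial_tu$ is a priori only a distribution. We replace it by $\partial_tw$, where
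$$
\partial_tw=\lambda(x,t)(u-w),
$$
and $1/\lambda$ is a small multiple of the local time scale of $u$. The errors caused by $\nabla\lambda$ are absorbed by a nonlinear correction of the test function. No pointwise gradient estimate for \eqref{eq} is needed.

Several ingredients come from earlier work. Without its error term, the identity \eqref{div} below is of the kind used in \cite{GS,SZ}; see \cite{Ou,HSW2} for this form with $N=n$. Regarding a subcritical equation as critical in a larger dimension is a familiar device, see for instance \cite{DEL}. Elliptic Liouville theorems were used to control peaks by dissipation in \cite{GK,Q}. Guo, Ouyang and Xie \cite{GOX} recently treated $(\partial_t-\Delta)^\alpha u=u^s$ on $\R^n$ by combining this with a local energy inequality and an iteration, and our outer scheme is of the same type as theirs. Our selection of peaks is a form of the doubling argument in \cite{PQS}. For constant $\lambda$, the function $w$ is the usual exponential time mollification \cite{Landes}.

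Section 3 contains two variational formulas for weak solutions. In Section 4 we prove the entropy estimate and exclude almost stationary peaks. In Section 5 we introduce the relaxation and bound its dissipation from above and below. Both main theorems are proved in Section 6.

\section{The Dirichlet problem and special solutions}

Let $\Omega\subset\R^n$ be a bounded smooth domain. A \emph{Dirichlet solution} is a solution $u$ of \eqref{eq} on $\Omega\times(T_1,T_2)$ which belongs to $L^p_{\rm loc}(T_1,T_2;W_0^{1,p}(\Omega))$ and whose extension by zero to $\R^n\times(T_1,T_2)$ is continuous.

\begin{theorem}\label{Dirichlet}
Assume \eqref{range} and $1<p<n$. There is a constant $C=C(\Omega,p,\sigma,s)$ such that every Dirichlet solution satisfies
$$
\|u(\cdot,t)\|_{L^\infty(\Omega)}\le C\left(1+(t-T_1)^{-\frac1b}+(T_2-t)^{-\frac1b}\right),\qquad T_1<t<T_2 .
$$
In particular, finite time blow-up is of type I, that is, $\|u(\cdot,t)\|_\infty=O((T_2-t)^{-1/b})$. Also, all global solutions obey one and the same bound for $t\ge T_1+1$.
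\end{theorem}

\begin{remark}
Special solutions show in what sense the results are optimal.
\begin{itemize}
\item[(1)] The function $u=\big(\frac b\sigma(T_2-t)\big)^{-1/b}$ solves \eqref{eq}. So the blow-up rate in \eqref{universal} is attained.
\item[(2)] If $p<n$ and $s\ge p^*-1$, there are positive stationary solutions on $\R^n$, see \cite{SZ}.
\item[(3)] If $s=\sigma$, then $e^{t/\sigma}$ is an entire solution. If $0<s<\sigma$, so is $\big(\frac{\sigma-s}{\sigma}t_+\big)^{1/(\sigma-s)}$.
\end{itemize}
When $\sigma<s\le p-1$, we have $a\le0$, so large values do not live on small spatial scales. We do not consider this regime.
\end{remark}

\begin{remark}
Two cases deserve mention.
\begin{itemize}
\item[(1)] When $\sigma=1$, we have $\partial_tu=\Delta_pu+u^s$ with $\max\{1,p-1\}<s<p^*-1$. The blow-up rate is $(T_2-t)^{-1/(s-1)}$.
\item[(2)] When $\sigma=p-1$, the diffusion in \eqref{eq} is, up to a constant, the $p$-Laplacian heat equation of \cite{KN,LLW}. The range \eqref{range} is then the elliptic range $p-1<s<p^*-1$ of \cite{SZ}.
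\end{itemize}
\end{remark}

From now on \eqref{range} is in force. Unless stated otherwise, $c$ and $C$ are positive constants depending only on $n,p,\sigma,s$. We write $X_f=|\nabla f|^{p-2}\nabla f$, omit $d\mu$ and $dt$ from most integrals, and denote by $|E|$ the measure of $E\subset M\times\R$. If $u$ solves \eqref{eq} on $(M,g)$ and $L>0$, then
\begin{equation}\label{scaling}
\tilde u(x,t)=L^{-1}u(x,t_0+L^{-b}t)\quad\text{solves \eqref{eq} on }(M,L^{2a}g).
\end{equation}

\section{Variational formulas for weak solutions}

We begin with the chain rule in time. For $r,w\ge0$, let $\Psi(r,w)$ be either $(r-w)_+$ or
$$
\Psi_\varepsilon(r,w)=r-w-\varepsilon\frac{(r-w)^2}{r+w},\qquad 0\le\varepsilon\le\frac16,
$$
with $\Psi_\varepsilon(0,0)=0$. These functions are Lipschitz, non-decreasing in $r$, and zero for $r=w$. Moreover $|\Psi_\varepsilon|\le2|r-w|$ and $\partial_w\Psi_\varepsilon\le-1+3\varepsilon\le-\frac12$. Define
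$$
\Phi(r,w)=\int_w^r\Psi(y,w)\,d(y^\sigma),\qquad\text{so that}\qquad\Phi_w(r,w)=\int_w^r\partial_w\Psi(y,w)\,d(y^\sigma).
$$

\begin{lemma}\label{chain}
Let $O\subset M$ be bounded and open, and let $u$ be a solution near $\overline O\times[t_1,t_2]$. Let $w\ge0$ be continuous on $\overline O\times[t_1,t_2]$, with $\nabla w\in L^p$ and $\partial_tw\in L^\infty$. Let $\chi\ge0$ be Lipschitz and vanish for $x$ outside a compact subset of $O$. Then, with $\Psi,\Phi,\Phi_w$ evaluated at $(u,w)$,
\begin{equation}\label{chainrule}
\int\chi\Phi\,\Big|_{t_1}^{t_2}-\iint\left(\Phi\,\partial_t\chi+\chi\Phi_w\,\partial_tw\right)+\iint\langle X_u,\nabla(\chi\Psi)\rangle=\iint\chi u^s\Psi .
\end{equation}
\end{lemma}

\begin{proof}
We use the convexity argument of Alt and Luckhaus \cite{AL}. Suppose first that $\chi$ vanishes near $t_1$ and $t_2$. Suppressing $x$, put $\Xi(t,r)=\chi(t)\Phi(r,w(t))$. Since $\Psi$ is monotone in $r$,
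$$
\Xi(t,u(t))-\Xi(t,u(t-h))\le\chi(t)\Psi(u(t),w(t))\left(u^\sigma(t)-u^\sigma(t-h)\right)
$$
for small $h$ of either sign. Divide by $h$ and integrate. The left side becomes
$$
\frac1h\iint\big(\Xi(t,u(t))-\Xi(t+h,u(t))\big)\longrightarrow-\iint\left(\Phi\,\partial_t\chi+\chi\Phi_w\,\partial_tw\right).
$$
By \eqref{eq} averaged between $t-h$ and $t$, the right side tends to $\iint(\chi u^s\Psi-\langle X_u,\nabla(\chi\Psi)\rangle)$. The two signs of $h$ give the two inequalities in \eqref{chainrule}. The general case follows by a cutoff in time, because $\int\chi\Phi$ is continuous in $t$.
\end{proof}

Take $\Psi=\Psi_0$, $w=0$ and $\chi=\zeta^p$, where $\zeta\ge0$ is Lipschitz with compact support. Young's inequality gives
\begin{equation}\label{Cacc}
\iint\zeta^p|\nabla u|^p\le C\iint\left(\zeta^pu^{s+1}+|\nabla\zeta|^pu^p+\zeta^{p-1}|\partial_t\zeta|u^{\sigma+1}\right).
\end{equation}

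Next we recall the $p$-Bochner formula in weak form, with a proof at the regularity we need. We view $\nabla X$ as an endomorphism of $TM$, and $\tr(\nabla X)^2$ denotes the trace of its square.

\begin{lemma}\label{Bochner}
Let $\phi\in W^{1,p}_{\rm loc}\cap L^\infty_{\rm loc}$ satisfy $\Delta_p\phi=P\in L^\infty_{\rm loc}$ on an open subset of $M$. Then $\phi\in C^1$ and $X=X_\phi\in W^{1,2}_{\rm loc}$. In the sense of distributions,
\begin{equation}\label{pBochner}
\nabla\cdot(\nabla_XX-PX)=\tr(\nabla X)^2+\Ric(X,X)-P^2,
\end{equation}
and almost everywhere
\begin{equation}\label{trace}
\tr(\nabla X)^2\ge\max\left\{\frac{P^2}n,\ c|\nabla X|^2\right\}.
\end{equation}
\end{lemma}

\begin{proof}
For a smooth vector field $X$ with $P=\nabla\cdot X$, \eqref{pBochner} is the Ricci identity. By density it holds for every $X\in W^{1,2}_{\rm loc}$.

Suppose that $T=BH$, where $B$ and $H$ are symmetric and the eigenvalues of $B$ lie between $1$ and $p-1$. Then $T$ is conjugate by $B^{1/2}$ to the symmetric matrix $B^{1/2}HB^{1/2}$. Hence
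\begin{equation}\label{algebra}
\tr\, T^2\ge\max\{(\tr\, T)^2/n,\ c|T|^2\}.
\end{equation}

On a small ball, let $\phi_j\in\phi+W_0^{1,p}$ solve $\nabla\cdot X_j=P_j$. Here $X_j=(|\nabla\phi_j|^2+1/j)^{(p-2)/2}\nabla\phi_j$, and the $P_j$ are smooth, uniformly bounded and converge to $P$ almost everywhere. The $\phi_j$ are smooth in the ball and bounded in $W^{1,p}\cap L^\infty$. By the interior estimates of \cite{DB,Tolk}, they are bounded in $C^{1,\alpha}_{\rm loc}$. By uniqueness they converge to $\phi$ in $C^1_{\rm loc}$. The matrix $\nabla X_j$ has the form $BH$. So \eqref{algebra} and \eqref{pBochner} for $X_j$, tested with $\zeta^2$, give
$$
\int\zeta^2|\nabla X_j|^2\le C\int\left(\zeta^2P_j^2+(|\nabla\zeta|^2+\zeta^2|\Ric|)|X_j|^2\right).
$$
Thus $X\in W^{1,2}_{\rm loc}$. On the open set $\{X\ne0\}$ we have $\nabla\phi=|X|^{q-2}X\in W^{1,2}_{\rm loc}$ and $\nabla X=|\nabla\phi|^{p-2}A\nabla^2\phi$, so \eqref{algebra} applies. On $\{X=0\}$, both $\nabla X$ and $P=\tr\nabla X$ vanish almost everywhere.
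\end{proof}

Define
$$
\Gamma_N(\phi)=\tr(\nabla X)^2+\Ric(X,X)-\frac{P^2}N .
$$
Where $\nabla\phi\neq0$, completing the square as in \cite{LLW} gives
$$
\Gamma_N(\phi)=\Big||\nabla\phi|^{p-2}\nabla^2\phi-\frac{\Delta_p\phi}{n}A^{-1}\Big|_A^2+\Big(\frac1n-\frac1N\Big)(\Delta_p\phi)^2+|\nabla\phi|^{2p-4}\Ric(\nabla\phi,\nabla\phi).
$$
The integral $\int\rho^{1-1/N}\Gamma_N(\phi)$ is the analogue of \eqref{LLW} for the R\'enyi entropy $-N\int\rho^{1-1/N}$. We now estimate it locally for $\rho=\phi^{-N}$.

\section{Entropy estimate for almost stationary solutions}

In this section $B_r=B(x_0,r)$ and $m=a(N+1)$.

\begin{proposition}\label{entropy}
Let $R\ge1$ and $\Ric\ge-R^{-2}$. Let $w\ge0$ be a bounded weak solution of $-\Delta_pw=w^s+f$ in $B_{2R}$, where $f\in L^\infty$. Then
\begin{equation}\label{entest}
\int_{B_R}w^m\le CR^{-N-1}\mu(B_{2R})+CR^{2s/a}\int_{B_{2R}}(w+1)^mf^2 .
\end{equation}
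\end{proposition}

\begin{proof}
By Lemma \ref{Bochner}, $w\in C^1$. Put $\bar w=w+R^{-1/a}$ and $\phi=\bar w^{-a}$, so that $0<\phi\le R$. By \eqref{abN}, we have $X:=X_\phi=-a^{p-1}\phi^{N/q}X_w$ and $\phi^{N/q}\bar w^s=\phi^{-1}$. Hence $P:=\Delta_p\phi=P_0+e$, where
$$
P_0=\frac1\phi\Big(\frac Nq|\nabla\phi|^p+a^{p-1}\Big),\qquad e=\frac{a^{p-1}}\phi\Big(\frac{w^s+f}{\bar w^s}-1\Big).
$$
Since $1-w/\bar w=(\phi/R)^{1/a}$,
\begin{equation}\label{e}
|e|\le C\phi^{-1}\left((\phi/R)^{1/a}+R^{s/a}|f|\right).
\end{equation}
In particular Lemma \ref{Bochner} applies to $\phi$. As $|\nabla\phi|^p=|X|^q$, we also have $P_0\in W^{1,2}_{\rm loc}\cap L^\infty_{\rm loc}$. Let
$$
Z=\nabla_XX-PX+\Big(1-\frac1N\Big)P_0X=\nabla_XX-\Big(\frac{P_0}N+e\Big)X .
$$
Differentiating $\phi P_0=\frac Nq|X|^q+a^{p-1}$ along $X$ gives
$$
\phi\langle X,\nabla P_0\rangle=N\langle\nabla\phi,\nabla_XX\rangle-P_0|\nabla\phi|^p=N\langle\nabla\phi,Z+eX\rangle .
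$$
Together with \eqref{pBochner}, this yields
\begin{equation}\label{div}
\nabla\cdot(\phi^{1-N}Z)=\phi^{1-N}\left[\Gamma_N(\phi)+(N-1)\,e\,\Big(\frac{|\nabla\phi|^p}\phi-\frac PN\Big)\right].
\end{equation}

By \eqref{trace} and $N>n$, we have $\Gamma_N(\phi)\ge c|\nabla X|^2-R^{-2}|X|^2$. Each of $|P|$, $P_0$ and $|\nabla\phi|^p/\phi$ is at most $C(|\nabla X|+|e|)$, and $|Z|\le C|X|(|\nabla X|+|e|)$. Let $0\le\xi\le1$ have compact support in $B_{2R}$, with $\xi=1$ on $B_R$ and $|\nabla\xi|\le2/R$. Put $k=N+1+2p+2/a$. Testing \eqref{div} with $\xi^k$ and using Young's inequality, we obtain
$$
\int\xi^k\phi^{1-N}P_0^2\le C\int\phi^{1-N}\left(R^{-2}\xi^{k-2}|X|^2+\xi^ke^2\right).
$$
Since $|X|^2\le C(\phi P_0)^{2/q}$, for every $\delta>0$ we have
$$
R^{-2}\xi^{k-2}|X|^2\le\delta\xi^kP_0^2+C_\delta\,\xi^{k-2p}R^{-2p}\phi^{2p-2}.
$$
Absorb the first term, then use $P_0\ge a^{p-1}/\phi$ and \eqref{e}. With $y=\phi/(R\xi)$ on $\{\xi>0\}$, we get
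$$
\int\xi^k\phi^{-N-1}\le C\int_{\{\xi>0\}}\xi^k\phi^{-N-1}\left(y^{2p}+y^{2/a}\right)+CR^{2s/a}\int_{B_{2R}}\phi^{-N-1}f^2 .
$$
For a small constant $y_0$, the part of the middle integral over $\{y\le y_0\}$ is absorbed on the left. On $\{y>y_0\}$ we have $\phi>y_0R\xi$ and $y\le1/\xi$. By the choice of $k$, the integrand there is at most $CR^{-N-1}$. Since $\phi^{-N-1}=\bar w^m$, \eqref{entest} follows.
\end{proof}

The next lemma is a standard De Giorgi argument.

\begin{lemma}\label{DeGiorgi}
Let $\Ric\ge-1$, and let $u\le2$ be a solution on $B_1\times(-1,1)$ with $u(x_0,0)=1$. Then $\int_{-1}^1\int_{B_1}u^m\ge c_0\mu(B_1)$, where $c_0=c_0(n,p,\sigma,s)>0$.
\end{lemma}

\begin{proof}
Multiply $\mu$ by a constant so that $\mu(B_1)=1$. The local Sobolev inequality \cite[Chapter 5]{SC} provides $\nu=\nu(n)>1$ such that $\|f\|_\nu\le C\int(|\nabla f|+|f|)$ for all $f\in W^{1,1}_0(B_1)$. For $j\geq0$ put
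$$
l_j=\tfrac34-2^{-j-2},\quad r_j=\tfrac12+2^{-j-1},\quad Q_j=B_{r_j}\times(-r_j,r_j),\quad Y_j=|Q_j\cap\{u>l_j\}| .
$$
Let $\zeta$ be a cutoff in $Q_j$, equal to $1$ on $Q_{j+1}$, with $|\nabla\zeta|+|\partial_t\zeta|\le C2^j$. Apply Lemma \ref{chain} with $\Psi=(r-w)_+$, $w=l_j$ and $\chi=\zeta^p$. Here $\Phi$ is comparable to $(u-l_j)_+^2$, because $l_j\ge\frac12$ and $u\le2$. For $f=\zeta^p(u-l_j)_+$ we find
$$
\sup_t\int f^2+\iint|\nabla f|^p\le C2^{pj}Y_j .
$$
By H\"older's inequality, $\iint(|\nabla f|+f)\le C2^jY_j$. Let $y(t)=\mu\{f(\cdot,t)>2^{-j-3}\}$. Then $\sup y\le C2^{(p+2)j}Y_j$ and $\int y^{1/\nu}dt\le C4^jY_j$. Therefore
$$
Y_{j+1}\le\int y\,dt\le C^{j+1}Y_j^{2-1/\nu}.
$$
If $Y_0$ were below a certain constant $c$, then $Y_j\to0$, and $u\le\frac34$ near $(x_0,0)$. This is false, so $Y_0\ge c$.
\end{proof}

\begin{proposition}\label{moves}
There are constants $R_0\ge1$ and $\delta_0>0$, depending only on $n,p,\sigma,s$, with the following property. Let $\Ric\ge-R_0^{-2}$, and let $u\le2$ be a solution on $B_{3R_0}\times(-1,1)$ with $u(x_0,0)=1$. Then, for every measurable function $h$ on $B_{3R_0}$,
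\begin{equation}\label{osc}
\int_{-1}^1\int_{B_{3R_0}}|u(x,t)-h(x)|\ge\delta_0\,\mu(B_1).
\end{equation}
\end{proposition}

\begin{proof}
If $\Ric\ge-R^{-2}$, the Bishop--Gromov theorem gives $\mu(B_{3R})\le CR^n\mu(B_1)$. So we can fix $R=R_0$ such that the first term on the right of \eqref{entest} is at most $\frac14c_0\mu(B_1)$.

Suppose that no $\delta_0$ exists. Then there is a sequence of manifolds, solutions $u$ and functions $h$ along which the left side of \eqref{osc} tends to zero, the measures being normalized by $\mu(B_1)=1$. We omit the index of the sequence. Only norms will converge, so no limit space is needed.

Fix $0\le\eta\in C_c^\infty(-1,1)$ with $\int\eta=1$, and put $v(x)=\int\eta(t)u(x,t)\,dt$. Then $0\le v\le2$ and $\|u-v\|_1\to0$. Since $u$, $v$ and $\mu(B_{3R})$ are bounded, $\|F(u)-F(v)\|_r\to0$ for every continuous $F$ and every $r<\infty$. By \eqref{Cacc}, $\nabla u$ is bounded in $L^p(B_{5R/2}\times\operatorname{supp}\eta)$.

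Let $\xi(x)$ be a cutoff in $B_{5R/2}$ with $\xi=1$ on $B_{2R}$ and $|\nabla\xi|\le C$. Lemma \ref{chain}, with $\Psi_0(u,v)$ and $\chi=\eta\xi$, gives
$$
\iint\eta\xi\langle X_u,\nabla(u-v)\rangle=\iint\Big(\eta'\xi\,\Phi(u,v)+\eta(u-v)\big(\xi u^s-\langle X_u,\nabla\xi\rangle\big)\Big)\to0 .
$$
For almost every $x$ we have $\int\eta\,\nabla(u-v)\,dt=0$, and hence
$$
\int\eta\langle X_u,\nabla(u-v)\rangle\,dt=\int\eta\langle X_u-X_v,\nabla(u-v)\rangle\,dt\ge0 .
$$
It follows that
\begin{equation}\label{step1}
\int_{-1}^1\int_{B_{2R}}\eta\langle X_u,\nabla(u-v)\rangle\to0 .
\end{equation}

Let $w$ minimize $\int_{B_{2R}}\big(\frac1p|\nabla w|^p+\frac12(w-v-v^s)^2\big)$ in $v+W_0^{1,p}(B_{2R})$. Truncation shows that $0\le w\le2+2^s$, and
\begin{equation}\label{replacement}
-\Delta_pw=v^s+v-w\quad\text{in }B_{2R}.
\end{equation}
Test \eqref{eq} with $\eta(v-w)$ and \eqref{replacement} with $v-w$. Since $\int\eta'=0$, we find, with all spatial integrals over $B_{2R}$,
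\begin{align*}
\iint\eta\langle X_u-X_w,\nabla(v-w)\rangle&=\iint\big(\eta(u^s-v^s)+\eta'(u^\sigma-v^\sigma)\big)(v-w)-\int(v-w)^2\\
&=o(1)-\int(v-w)^2 .
\end{align*}
Also $\iint\eta\langle X_w,\nabla(u-v)\rangle=0$. Adding \eqref{step1}, we obtain
$$
0\le\iint\eta\langle X_u-X_w,\nabla(u-w)\rangle=o(1)-\int(v-w)^2 .
$$
Thus $\|v-w\|_2\to0$. Consequently $-\Delta_pw=w^s+f$, where $f=v^s-w^s+v-w$ is bounded and $\|f\|_2\to0$. Lemma \ref{DeGiorgi} and Proposition \ref{entropy} now give
$$
c_0\le\int_{-1}^1\int_{B_1}u^m=2\int_{B_1}w^m+o(1)\le\frac{c_0}2+o(1),
$$
which is a contradiction.
\end{proof}

\section{Relaxation and energy dissipation}

This section has two parameters, $K\ge3R_0$ and $\Lambda\ge\Lambda_0$, where $\Lambda_0\geq1$ is a sufficiently large constant. \emph{The constants $c$, $C$ and $\Lambda_0$ do not depend on $K$ or $\Lambda$.} Put
$$
\tau=\min\{a,b,\tfrac13\},\qquad c_*=1-2^{-\tau}<\tfrac14,\qquad\ell=s+1+b=Na+b .
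$$
Since $\sigma+1<p^*$, we can fix $\gamma$ with
\begin{equation}\label{gamma}
\max\{2,p,\sigma+1\}<\gamma<\max\{2p,p^*\}.
\end{equation}

For $z=(x,t)$ and $z'=(x',t')$, define the metric
$$
\dd(z,z')=c_*\max\left\{\big(d(x,x')/K\big)^{\tau/a},\ |t-t'|^{\tau/b}\right\}.
$$
Its open balls $\Q(z,r)$ are cylinders:
\begin{equation}\label{cyl}
\Q(z,c_*L^{-\tau})=B(x,KL^{-a})\times(t-L^{-b},t+L^{-b}).
\end{equation}
Fix $z_0$ and write $\Q_r=\Q(z_0,r)=O_r\times I_r$. Throughout this section we assume that
\begin{equation}\label{normal}
\Ric\ge-K^{-2},\qquad u\text{ is a solution in a neighbourhood of }\overline{\Q_3}.
\end{equation}

We first construct a slowly varying majorant of $u$. Let
$$
\rr(z)=\min\Big\{1,\ \min_{z'\in\overline{\Q_3}}\big(u(z')^{-\tau}+\dd(z,z')\big)\Big\}.
$$
The function $\rr$ is $1$-Lipschitz for $\dd$ and has a positive lower bound, depending on $u$. On $\overline{\Q_3}$ we have $u\le\rr^{-1/\tau}$. Call $z'\in\overline{\Q_3}$ a \emph{peak} if $u(z')=\rr(z')^{-1/\tau}$. If $\rr(z)<1$ and $z'$ attains the inner minimum, then
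$$
\rr(z')\le u(z')^{-\tau}=\rr(z)-\dd(z,z')\le\rr(z').
$$
So $z'$ is a peak, and
\begin{equation}\label{peak}
\rr(z)=\rr(z')+\dd(z,z').
\end{equation}

To obtain a majorant which is Lipschitz in the usual sense, write $L'=\rr(z')^{-1/\tau}$ and set
$$
U(z)=\sup_{z'\in M\times\R}L'\left(1-K^{-1}(L')^a\,d(x,x')-(L')^b|t-t'|\right)_+ .
$$
By \eqref{cyl}, the function indexed by $z'$ vanishes outside $\Q(z',c_*\rr(z'))$. On this set $\rr$ lies between $\frac34\rr(z')$ and $\frac54\rr(z')$. Hence $U$ is bounded and Lipschitz, and
\begin{equation}\label{U}
1\le\rr^{-1/\tau}\le U\le C\rr^{-1/\tau},\qquad|\nabla U|\le CK^{-1}U^{1+a},\qquad|\partial_tU|\le CU^{1+b}.
\end{equation}

Now fix $1\le r<r'\le2$ and put $\theta=(r'-r)/3$. Each of the two components of $I_{r+2\theta}\setminus I_{r+\theta}$ has length at least $\theta$. So we can choose $t_1<t_2$, one in each component, such that
\begin{equation}\label{times}
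\int_{O_{r'}}U^{s+1}(\cdot,t_i)\le\frac1\theta\iint_{\Q_{r'}}U^{s+1},\qquad i=1,2 .
\end{equation}
Define the \emph{relaxation} $w$ of $u$ on $O_3\times[t_1,t_2]$ by
\begin{equation}\label{relax}
\partial_tw=\lambda(u-w),\qquad w(\cdot,t_1)=0,\qquad\lambda=\Lambda U^b .
\end{equation}
Explicitly, $w(t)=\int_{t_1}^t\lambda(t')u(t')\exp(-\int_{t'}^t\lambda)\,dt'$. Thus $w\ge0$ is continuous, $\partial_tw$ is bounded, and $\nabla w,\nabla\partial_tw\in L^p$. By \eqref{U}, $\partial_t(2U)\ge\lambda(u-2U)$ if $\Lambda_0$ is large. Therefore $w\le2U$. The \emph{dissipation} is
$$
D=\lambda^2(u-w)(u^\sigma-w^\sigma)\ge0 .
$$
Write $\psi=u-w$, $S=u+w\le3U$ and $y=\psi/S\in[-1,1]$, with $y=0$ where $S=0$. We have $\psi(u^\sigma-w^\sigma)\ge cS^{\sigma+1}y^2$. Since $\gamma>\sigma+1$, it follows that
\begin{equation}\label{Dlower}
D\ge c\lambda^2U^{\sigma+1-\gamma}S^{\gamma-2}\psi^2=c\Lambda^2U^\ell J,\qquad J:=(S/U)^\gamma y^2 .
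\end{equation}

\begin{proposition}\label{upper}
Let $\omega=\Lambda^{\frac{\gamma-2p}{\gamma-p}}K^{-\frac{p\gamma}{\gamma-p}}$. Then
$$
\iint_{\Q_{r+\theta}}D\le C\omega\iint_{\Q_{r'}}U^\ell+C\Lambda\theta^{-p-1}\iint_{\Q_{r'}}U^{\ell-\tau}.
$$
\end{proposition}

\begin{proof}
Let $\xi(x)$ be a cutoff in $O_{r+2\theta}$, equal to $1$ on $O_{r+\theta}$, with $|\nabla\xi|\le C/\theta$. We apply Lemma \ref{chain} with $\chi=\xi\lambda$ and $\Psi=\Psi_\varepsilon$. If $p\le2$ we take $\varepsilon=0$. If $p>2$, then $\varepsilon>0$ is chosen in Step 2.

\emph{Step 1. Time derivative and source.} The properties of $\Psi_\varepsilon$ give $|\Phi|\le2\lambda^{-2}D$ and $-\lambda\Phi_w\partial_tw\ge\frac12D$. By \eqref{U}, $|\partial_t\lambda|\le C\lambda^2/\Lambda$. Hence
\begin{equation}\label{time}
-\Phi\,\partial_t\chi-\chi\Phi_w\,\partial_tw\ge\Big(\frac12-\frac C\Lambda\Big)\xi D,\qquad|\chi\Phi|\le C\Lambda U^{s+1}.
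\end{equation}
Next, $\Psi\le\psi$ and $|u^s-w^s|\le CU^b|u^\sigma-w^\sigma|$. So
\begin{equation}\label{source}
\lambda u^s\Psi\le w^s\partial_tw+\lambda(u^s-w^s)\psi\le\partial_t\frac{w^{s+1}}{s+1}+\frac C\Lambda D .
\end{equation}

\emph{Step 2. Diffusion.} By \eqref{U}, $|\nabla\lambda|\le\lambda H$ with $H=CU^a/K$. Let $G=\langle X_u-X_w,\nabla\psi\rangle\ge0$. Since $\lambda\psi=\partial_tw$,
\begin{equation}\label{diff1}
\langle X_u,\nabla(\lambda\psi)\rangle\ge\frac1p\partial_t|\nabla w|^p+\lambda G-\lambda H|\psi|\,|X_u-X_w| .
\end{equation}
We claim that
\begin{equation}\label{diff2}
\langle X_u,\nabla(\lambda\Psi)\rangle\ge\frac1p\partial_t|\nabla w|^p-C\lambda(HS)^p|y|^{\min\{p,2\}} .
\end{equation}
If $p\le2$, then $|X_u-X_w|^q\le CG$, and \eqref{diff2} follows from \eqref{diff1} by Young's inequality.

Let $p>2$. We use the elementary inequalities
$$
G\ge c\left(|\nabla u|^{p-2}|\nabla\psi|^2+|\nabla\psi|^p\right),\qquad|X_u-X_w|\le C\left(|\nabla u|^{p-2}|\nabla\psi|+|\nabla\psi|^{p-1}\right).
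$$
Together with $|y|^p\le y^2$, they give
\begin{equation}\label{diff3}
H|\psi|\,|X_u-X_w|\le\tfrac12G+Cy^2|\nabla u|^{p-2}(HS)^2+Cy^2(HS)^p .
\end{equation}
The middle term is the reason for the correction in $\Psi_\varepsilon$. Almost everywhere,
$$
\nabla(\psi^2/S)=(2y+y^2)\nabla\psi-2y^2\nabla u .
$$
Therefore
\begin{align*}
-\langle X_u,\nabla(\lambda\psi^2/S)\rangle&\ge\lambda\left(2y^2|\nabla u|^p-3|y|\,|\nabla u|^{p-1}|\nabla\psi|-y^2|\nabla u|^{p-1}HS\right)\\
&\ge\lambda\left(y^2|\nabla u|^p-C_1G-Cy^2(HS)^p\right).
\end{align*}
Take $\varepsilon=\min\{\frac16,\frac1{2C_1}\}$, multiply the last inequality by $\varepsilon$, and add it to \eqref{diff1}. By Young's inequality, the middle term in \eqref{diff3} is at most $\varepsilon y^2|\nabla u|^p+Cy^2(HS)^p$. This proves \eqref{diff2}.

By \eqref{gamma}, $2p/\gamma\le\min\{p,2\}$. Also $b+(a+1)p=\ell$. Using Young's inequality and \eqref{Dlower}, we can therefore bound the error in \eqref{diff2} as follows:
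\begin{equation}\label{error}
C\lambda(HS)^p|y|^{\min\{p,2\}}\le C\Lambda K^{-p}U^\ell J^{p/\gamma}\le\tfrac18D+C\omega U^\ell .
\end{equation}

\emph{Step 3. Integration.} Insert \eqref{time}, \eqref{source}, \eqref{diff2} and \eqref{error} into \eqref{chainrule}. The integral of $\xi\,\partial_t|\nabla w|^p$ is non-negative, since $w(\cdot,t_1)=0$. The other terms at $t_1$ and $t_2$ are controlled by \eqref{times}. If $\Lambda_0$ is large, we obtain
\begin{equation}\label{integrated}
\frac14\iint\xi D\le C\omega\iint_{\Q_{r'}}U^\ell+\frac{C\Lambda}\theta\iint_{\Q_{r'}}U^{\ell-b}+\frac{C\Lambda}\theta\iint_{\Q_{r+2\theta}}U^{b+1}|\nabla u|^{p-1},
\end{equation}
where the last term comes from $\nabla\xi$. To estimate it, note that
$$
U^{b+1}|\nabla u|^{p-1}\le U^{b-a}|\nabla u|^p+U^{\ell-a}.
$$
Let $\zeta_0$ be a cutoff in $\Q_{r'}$, equal to $1$ on $\Q_{r+2\theta}$, with first derivatives bounded by $C/\theta$. Apply \eqref{Cacc} with $\zeta=\zeta_0U^{(b-a)/p}$. By \eqref{U} and $u\le U$,
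$$
\iint_{\Q_{r+2\theta}}U^{b-a}|\nabla u|^p\le C\theta^{-p}\iint_{\Q_{r'}}U^{\ell-a}.
$$
Since $U\ge1$ and $\tau\le\min\{a,b\}$, the proposition follows from \eqref{integrated}.
\end{proof}

The entropy estimate gives a bound in the opposite direction.

\begin{proposition}\label{lower}
Let $E=\Q_r\cap\{\rr<\theta\}$. Then
$$
\iint_EU^\ell\le CK^n\iint_{\Q_{r+\theta}}D .
$$
\end{proposition}

\begin{proof}
For each $z\in E$ choose a peak $z'=(x',t')$ satisfying \eqref{peak}. We call $\Q(z',c_*\rr(z'))$ its \emph{cell}. By \eqref{peak}, the cell lies in $\Q(z,\rr(z))\subset\Q_{r+\theta}$.

\emph{Step 1. Dissipation in one cell.} Let $L=u(z')=\rr(z')^{-1/\tau}\ge1$. On the cell, $u\le(1-c_*)^{-1/\tau}L=2L$ and $cL\le U\le CL$. Rescale $u$ and $w$ by \eqref{scaling} around $t'$. By \eqref{cyl}, the cell becomes $B_K\times(-1,1)$, where balls are centred at $x'$. Since $K\ge3R_0$, Proposition \ref{moves} applies to $\tilde u$.

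We have $\partial_t\tilde w=\tilde\lambda(\tilde u-\tilde w)$ with $\tilde\lambda=L^{-b}\lambda\ge c$. By \eqref{Dlower} and $\gamma>2$, the function $\tilde D=L^{-\ell}D$ satisfies
$$
\tilde D\ge c\tilde\lambda^2(\tilde u+\tilde w)^{\gamma-2}(\tilde u-\tilde w)^2\ge c\left(|\tilde u-\tilde w|^\gamma+|\partial_t\tilde w^{\gamma/2}|^2\right).
$$
For $|t|<1$,
$$
|\tilde w(x,t)-\tilde w(x,0)|^\gamma\le\big|\tilde w^{\gamma/2}(x,t)-\tilde w^{\gamma/2}(x,0)\big|^2\le\int_{-1}^1|\partial_t\tilde w^{\gamma/2}|^2\,dt .
$$
Hence $\iint|\tilde u-\tilde w(\cdot,0)|^\gamma\le C\iint\tilde D$, both integrals being over $B_{3R_0}\times(-1,1)$. By \eqref{osc}, H\"older's inequality and the Bishop--Gromov theorem, the left side is at least $c$ times the volume of $B_1$. In the original variables, this reads
\begin{equation}\label{quantum}
\iint_{\Q(z',c_*\rr(z'))}D\ge cL^{s+1}\mu\big(B(x',L^{-a})\big).
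\end{equation}

\emph{Step 2. Summation.} Choose a maximal disjoint family of these cells. It is finite, because $\rr$ has a positive lower bound. Denote the centres by $z_j=(x_j,t'_j)$, and put $\rr_j=\rr(z_j)$ and $L_j=\rr_j^{-1/\tau}$.

Let $z\in E$. The cell of $z'$ meets the cell of some $z_j$, so $\dd(z',z_j)\le\frac14(\rr(z')+\rr_j)$. Since $\rr$ is $1$-Lipschitz, we get $\rr_j\le\frac53\rr(z')$ and $\dd(z',z_j)\le\frac23\rr(z')$. By \eqref{peak},
$$
\rr_j+\dd(z,z_j)\le3\rr(z)<1 .
$$
In view of \eqref{U}, it follows that
\begin{equation}\label{sum}
\iint_EU^\ell\le C\sum_j\iint_{\Q(z_j,1)}\big(\rr_j+\dd(\cdot,z_j)\big)^{-\ell/\tau}.
\end{equation}
For integers $i\geq0$ with $2^i\rr_j\le2$, \eqref{cyl}, \eqref{normal} and the Bishop--Gromov theorem give
$$
|\Q(z_j,2^i\rr_j)|\le CK^n\,2^{i(na+b)/\tau}L_j^{-b}\mu\big(B(x_j,L_j^{-a})\big).
$$
Since $\ell=Na+b>na+b$, the sum over dyadic shells converges. Thus the $j$-th term of \eqref{sum} is at most $CK^nL_j^{s+1}\mu(B(x_j,L_j^{-a}))$. We conclude by \eqref{quantum} and the disjointness of the cells.
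\end{proof}

\section{Universal estimates and the Liouville theorem}

\begin{proposition}\label{bound}
There are constants $K$ and $C$, depending only on $n,p,\sigma,s$, such that \eqref{normal} implies $u(z_0)\le C$.
\end{proposition}

\begin{proof}
Let $F(r)=\iint_{\Q_r}U^\ell$. This is finite, and $U$ does not depend on $r$, $r'$ or $\Lambda$. On $\Q_r\setminus E$ we have $U\le C\theta^{-1/\tau}$. Propositions \ref{upper} and \ref{lower} therefore give
$$
F(r)\le C_2K^n\omega F(r')+CK^n\Lambda\theta^{-p-1}\iint_{\Q_{r'}}U^{\ell-\tau}+C\theta^{-\ell/\tau}|\Q_2| .
$$
We choose the parameters so that $C_2K^n\omega\le\frac14$.
\begin{itemize}
\item If $\gamma<2p$, the exponent of $\Lambda$ in $\omega$ is negative. We take $K=3R_0$ and $\Lambda$ large.
\item If $\gamma\ge2p$, then $\gamma<p^*$ by \eqref{gamma}, that is, $n<\frac{p\gamma}{\gamma-p}$. We take $\Lambda=\Lambda_0$ and $K$ large.
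\end{itemize}
Now $K$ and $\Lambda$ depend only on $n,p,\sigma,s$. With $\beta=(p+1)\ell/\tau$, Young's inequality gives
$$
F(r)\le\tfrac12F(r')+C(r'-r)^{-\beta}|\Q_2|,\qquad1\le r<r'\le2 .
$$
Iterate along $r_i=2-\varsigma^i$, where $\varsigma^\beta=\frac34$. Since $F(2)<\infty$, we obtain $F(1)\le C|\Q_2|$.

Let $L=\rr(z_0)^{-1/\tau}\ge\max\{1,u(z_0)\}$. On $\Q(z_0,\rr(z_0))\subset\Q_1$ we have $U\ge cL$. By the Bishop--Gromov theorem, this cylinder has measure at least $cL^{-na-b}|\Q_2|$. Hence
$$
L^{a(N-n)}=L^{\ell-na-b}\le C .
$$
Since $N>n$, this bounds $u(z_0)$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
Fix $(x_0,t_0)\in\Omega\times(T_1,T_2)$. Let $\Theta\geq0$ be the sum in parentheses in \eqref{universal} at this point, and let $L>C_3\Theta$. If the constant $C_3$ is large enough, the rescaled manifold and solution in \eqref{scaling} satisfy \eqref{normal} with $z_0=(x_0,0)$. Proposition \ref{bound} gives $u(x_0,t_0)\le CL$. Letting $L\downarrow C_3\Theta$ proves \eqref{universal}. If $\Ric\ge0$ and $u$ is entire, then $\Theta=0$ at every point, so $u\equiv0$.
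\end{proof}

For the Dirichlet problem we need the half-space Liouville theorem of Zou \cite{Zou}: \emph{if $1<p<n$ and $p-1<s<p^*-1$, then every non-negative weak solution $v\in C^1(\overline{\R^n_+})$ of $-\Delta_pv=v^s$ in $\R^n_+$ which vanishes on $\partial\R^n_+$ is zero.}

\begin{proof}[\bf Proof of Theorem \ref{Dirichlet}]
Constants may now depend on $\Omega$. Extend $u$ by zero. The proof of Lemma \ref{chain} remains valid when the support of $\chi$ meets $\partial\Omega$, provided $\Psi(u,w)\in L^p(t_1,t_2;W_0^{1,p}(\Omega))$. This holds for $u$ itself, for $(u-l)_+$ with $l>0$, and for $\Psi_\varepsilon(u,w)$ with $w$ given by \eqref{relax}. So \eqref{Cacc}, Lemma \ref{DeGiorgi} and Proposition \ref{upper} hold for the extension, in any dilate of $\Omega$.

We claim that there are $R_0$ and $\delta_0$ such that Proposition \ref{moves} holds for extended Dirichlet solutions in every dilate of $\Omega$ by a factor at least $R_0$. Suppose not. After translations, we find dilates $\Omega_i\ni0$ by factors at least $i$, extended Dirichlet solutions $u_i$, and functions $h_i$, such that
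$$
u_i(0,0)=1,\qquad u_i\le2\ \text{ on }B_{3i}\times(-1,1),\qquad\int_{-1}^1\int_{B_{3i}}|u_i-h_i|\to0 .
$$
Along a subsequence, $\Omega_i$ converges locally to a set $\Omega_\infty$, which is $\R^n$ or an open half-space. Let $v_i=\int\eta u_i\,dt$, as in the proof of Proposition \ref{moves}. By \eqref{Cacc}, the $v_i$ are bounded in $W^{1,p}_{\rm loc}(\R^n)$. So a subsequence converges in $L^1_{\rm loc}$ to some $v\in W^{1,p}_{\rm loc}(\R^n)$ with $0\le v\le2$. The $u_i$ converge to the same limit. Hence $v=0$ almost everywhere outside $\Omega_\infty$, and $v\not\equiv0$ by Lemma \ref{DeGiorgi}.

Let $B(x,3R)$ be any ball with closure in $\Omega_\infty$. The proof of Proposition \ref{moves} gives uniformly bounded solutions $w_i$ of $-\Delta_pw_i=v_i^s+v_i-w_i$ in $B(x,2R)$ with $\|w_i-v_i\|_2\to0$. By \cite{DB,Tolk}, they converge to $v$ in $C^1_{\rm loc}$. Thus $-\Delta_pv=v^s$ in $\Omega_\infty$. If $\Omega_\infty=\R^n$, this contradicts Theorem \ref{main}. Otherwise $v$ is bounded and has zero trace on $\partial\Omega_\infty$, so it is $C^1$ up to the boundary by \cite{Lieb}. This contradicts Zou's theorem, and the claim is proved.

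In the proof of Proposition \ref{lower} we rescale only by factors $L\ge1$. Therefore Propositions \ref{lower} and \ref{bound} hold in all dilates of $\Omega$ by a factor at least $R_0$. We conclude as in the proof of Theorem \ref{main}, taking
$$
L=C_3\left(1+(t_0-T_1)^{-1/b}+(T_2-t_0)^{-1/b}\right)
$$
with $C_3$ large.
\end{proof}

\end{document}
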